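\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{question}[prop]{Question}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\inv}{^{-1}}
\newcommand{\se}{\subseteq}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sO}{\mathscr{O}}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Commensurated subgroups of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a semi-simple Lie group of real rank at least two which has a simple factor with property~(T); for instance, any lattice in $\SL_n(\RR)$ with $n\geq 3$. We prove that every commensurated subgroup of $\Gamma$ is finite or of finite index. This confirms the Margulis--Zimmer conjecture for these lattices, whether uniform or not.

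More generally, we show that every action of $\Gamma$ by automorphisms of a totally disconnected locally compact group preserves a compact open subgroup. In particular, any homomorphism from $\Gamma$ to such a group has discrete or relatively compact image.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection*{On commensurated subgroups}

Caprace and Monod~\cite{CM11} proved that a compactly generated totally disconnected locally compact group which is just-non-compact is either discrete or built from finitely many topologically simple groups. They illustrate the discrete alternative with lattices of higher rank, which are just-infinite modulo their centre by Margulis' normal subgroup theorem. Can such a lattice also be mapped densely into a group of the other kind?

This is a question about commensurated subgroups. Two subgroups are \textbf{commensurable} if their intersection has finite index in both, and a subgroup is \textbf{commensurated} if it is commensurable with all its conjugates. The commensurated subgroups of a group $\Gamma$ are precisely the pre-images of compact open subgroups under homomorphisms from $\Gamma$ to totally disconnected locally compact groups.

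Margulis and Zimmer conjectured in the late 1970s that the normal subgroup theorem extends to commensurated subgroups; see~\cite{SW} for the history. For irreducible lattices in semi-simple Lie groups of rank at least two, the conjecture asserts that every commensurated subgroup is finite or of finite index. It appears in this form as Problem~7.1 in the list of Caprace and Monod~\cite{CM18}.

The first cases are due to Venkataramana~\cite{Ven}. Shalom and Willis~\cite{SW} treated Chevalley groups over rings of integers, such as $\SL_n(\ZZ)$ for $n \geq 3$, by combining Willis' scale function with bounded generation by unipotent elements. These results concern non-uniform lattices. According to~\cite{CM18}, the conjecture was not known for any uniform lattice, and we are not aware of a later example. We prove the following.

\begin{ithm}\label{thm:MZ}
Let $H$ be a connected semi-simple Lie group with finite centre, without compact factor and of real rank at least two. Assume that some simple factor of $H$ has Kazhdan's property~{\upshape(T)}. Let $\Gamma<H$ be an irreducible lattice.

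Then every commensurated subgroup of $\Gamma$ is finite or of finite index.
\end{ithm}

The assumption on property~(T) holds as soon as some simple factor has rank at least two. In particular, the theorem covers \emph{all} lattices in simple Lie groups of higher rank with finite centre. It leaves out exactly the products of groups locally isomorphic to $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$, for which we do not settle the conjecture.

\subsection*{Totally disconnected targets}

Theorem~\ref{thm:MZ} is a consequence of a fixed point theorem, in which nothing is assumed about the group acted upon.

\begin{ithm}\label{thm:fixed}
Let $\Gamma$ be as in Theorem~\ref{thm:MZ}. Then every action of $\Gamma$ by topological automorphisms of a totally disconnected locally compact group $G$ preserves some compact open subgroup of~$G$.
\end{ithm}

When $G$ is a finite-dimensional vector space over a non-Archimedean local field, this is Margulis' theorem that the linear representations of $\Gamma$ over such a field are bounded. In the language of abstract groups, Theorem~\ref{thm:fixed} gives what Shalom and Willis call the \emph{outer commensurator-normaliser property}.

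\begin{icor}\label{cor:outer}
Let $\Gamma$ be as in Theorem~\ref{thm:MZ}, let $\varphi\colon\Gamma\to\Delta$ be a homomorphism to any group and let $\Lambda<\Delta$ be a subgroup commensurated by $\varphi(\Gamma)$. Then $\varphi(\Gamma)$ normalises a subgroup of $\Delta$ commensurable with $\Lambda$.
\end{icor}

The opening question has therefore a negative answer for these lattices.

\begin{icor}\label{cor:targets}
Let $\Gamma$ be as in Theorem~\ref{thm:MZ}.
\begin{enumerate}[(i)]
\item A homomorphism from $\Gamma$ to a totally disconnected locally compact group either has finite kernel and discrete image, or has relatively compact image.
\item No non-discrete topologically simple totally disconnected locally compact group contains a dense homomorphic image of $\Gamma$.
\item An action of $\Gamma$ on a connected locally finite graph has either finite vertex stabilisers or finite orbits.
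\end{enumerate}
\end{icor}

\subsection*{Arithmetic groups and commensurators}

The conjecture of Margulis and Zimmer also has an $S$-arithmetic form, which allows for the obvious commensurated subgroups such as $\SL_3(\ZZ)$ in $\SL_3(\ZZ[1/p])$. We write $\sO_S$ for the ring of $S$-integers of a number field.

\begin{icor}\label{cor:Sarith}
Let $\GG$ be a simply connected absolutely almost simple algebraic group over a number field $k$, and let $S$ be a finite set of places containing the set $S_\infty$ of Archimedean ones. Assume that $\prod_{v\in S_\infty}\GG(k_v)$ has real rank at least two and has a non-compact simple factor with property~{\upshape(T)}.

Then every infinite commensurated subgroup of $\GG(\sO_S)$ is commensurable with $\GG(\sO_T)$ for some $S_\infty\se T\se S$.
\end{icor}

Greenberg and Shalom asked whether a Zariski-dense discrete subgroup of a simple Lie group with dense commensurator must be a lattice; see~\cite{BFML}. In higher rank, we obtain a positive answer whenever the commensurator contains a lattice.

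\begin{icor}\label{cor:GS}
Let $H$ be a connected simple Lie group with finite centre and of real rank at least two. If an infinite discrete subgroup $\Lambda<H$ is commensurated by a lattice $\Gamma<H$, then $\Lambda$ is a lattice commensurable with $\Gamma$.
\end{icor}

\subsection*{On the proof}

Fix a compact open subgroup $U<G$. Along the orbits of a diagonal flow $(a_t)$ on $\Gamma\backslash H$, the logarithm of the index of $U\cap\gamma U$ in $U$ grows at some average rate. If there is no invariant compact open subgroup, property~(T) forces this rate to be positive. On the other hand, we shall realise the rate through a cocycle with values in the multiplicative group $\QQ_{>0}$, defined on a large subgroup of the centraliser of the flow. Higher rank provides a spectral gap in that centraliser. The spectral gap makes the cocycle cohomologous to a homomorphism along the flow, and a homomorphism from a divisible group to $\QQ_{>0}$ is trivial.

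Several ingredients have precedents. Playing Lyapunov exponents against property~(T) is familiar from Margulis' superrigidity~\cite{Mar} and from the work of Brown, Fisher and Hurtado~\cite{BFH}. Our cocycle is modelled on a theorem of Baumgartner and Willis~\cite{BW}, which computes the scale of a single automorphism as its modulus on the closure of a contraction group. The use of a commuting subgroup with spectral gap goes back at least to Shalom~\cite{Sha} and Popa~\cite{Popa}. Lemma~\ref{lem:core} is the theorem of Schlichting~\cite{Sch} and Bergman--Lenstra~\cite{BL}, and we recall its proof following Wagner~\cite{Wag}. What is new is the construction of the cocycle for an arbitrary group $G$ and the resulting Proposition~\ref{prop:drift}.

\section{Basic tools}

\subsection*{Generalities on lattices}

From now on, $H$ is a connected semi-simple Lie group with finite centre, without compact factor and of real rank at least two, and $\Gamma<H$ is an irreducible lattice. Thus $\Gamma H_1$ is dense in $H$ for every simple factor $H_1$. Property~(T) will not be assumed until Section~\ref{sec:invariant}.

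We endow $Y=\Gamma\backslash H$ with its invariant probability measure. The group $H$ acts on $Y$ on the right, and on $L^2(Y)$ by $(\kappa(h)f)(y)=f(yh)$. We write $L^2_0(Y)$ for the functions of mean zero. A $\Gamma$-invariant function of $g\in H$ will be viewed as a function of $y=\Gamma g$.

\begin{thm}[Margulis~{\cite[Chapters IV and IX]{Mar}}]\label{thm:NST}
The group $\Gamma$ is finitely generated, and each of its normal subgroups is finite or of finite index. In particular, every homomorphism $\Gamma\to\RR$ is trivial.\qed
\end{thm}

Fix a word length $|\cdot|$ on $\Gamma$. Given a Borel fundamental domain $D\se H$ for the left action of $\Gamma$, define $\gamma(g)\in\Gamma$ by $g\in\gamma(g)D$. The next fact is well known; compare~\cite[\S\,2]{Sha}.

\begin{lem}\label{lem:integrable}
One can choose $D$ so that, for every $h\in H$, the function $\Gamma g\mapsto|\gamma(g)\inv\gamma(gh)|$ belongs to $L^2(Y)$, with a norm that is bounded when $h$ ranges over a compact set.
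\end{lem}

\begin{proof}
Let $d$ be a left-invariant Riemannian metric on $H$ and set $r(\Gamma g)=d(\Gamma,g)$. By reduction theory, $r\in L^2(Y)$; see~\cite[\S\,5]{KM}. Choose $D$ such that $d(1,g)\leq r(\Gamma g)+1$ for all $g\in D$. Then
$$d\big(\gamma(g),\gamma(gh)\big)\leq r(y)+r(yh)+d(1,h)+2 .$$
It remains to recall that the word metric of $\Gamma$ is quasi-isometric to the restriction of $d$, by the theorem of Lubotzky, Mozes and Raghunathan~\cite{LMR}.
\end{proof}

We fix such a domain $D$. By a \textbf{diagonal flow} we mean a non-trivial one-parameter subgroup $(a_t)_{t\in\RR}$ which is $\RR$-diagonalisable in the adjoint representation. We shall use three standard facts on unitary representations.

\begin{thm}\label{thm:spectral}
Let $H_1$ be a simple factor of $H$, let $K_1<H_1$ be a maximal compact subgroup and let $(a_t)$ be a diagonal flow in $H_1$.
\begin{enumerate}[(i)]
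\item Let $\pi$ be a unitary representation of $H_1$ without almost invariant vectors. Then some tensor power of $\pi$ is weakly contained in the regular representation. Moreover, $\la\pi(a_t)v,v\ra$ tends to zero exponentially fast as $t\to\infty$, for every $K_1$-invariant vector $v$.
\item The representation of $H_1$ on $L^2_0(Y)$ has no almost invariant vectors.
\item For $t\neq0$, the transformation $a_t$ of $Y$ is mixing.
\end{enumerate}
\end{thm}

\begin{proof}
For~(i), see~\cite{Cow} and~\cite{CHH}, as well as~\cite[\S\,3]{KM}. Assertion~(ii) is the strong spectral gap; see~\cite[Theorem~1.12]{KM} for non-uniform lattices and~\cite{KS} in general. It is immediate from irreducibility when $H_1$ has property~(T). Assertion~(iii) is Moore's theorem; see~\cite[\S\,2.2]{Zim}.
\end{proof}

The following lemma is the main use that we make of higher rank.

\begin{lem}\label{lem:commuting}
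Every simple factor $H_1$ of $H$ contains a diagonal flow $(a_t)$ with the following property. There are a finite set $M\se H$ centralising $(a_t)$ and a constant $C$ such that
\begin{equation}\label{eq:gap}
\|f\|\leq C\,\max_{m\in M}\|\kappa(m)f-f\|\qquad\text{for all } f\in L^2_0(Y).
\end{equation}
\end{lem}

\begin{proof}
If $H_1$ has rank at least two, choose $(a_t)$ in the kernel of a restricted root of $H_1$. Its centraliser in $H_1$ contains a closed subgroup $J$ locally isomorphic to $\SL_2(\RR)$. If $H_1$ has rank one, choose any diagonal flow in $H_1$ and take such a subgroup $J$ in another simple factor.

In both cases $J$ lies in a simple factor and contains a discrete free subgroup $\Sigma$ of rank two. By Theorem~\ref{thm:spectral}(i) and~(ii), some tensor power of $L^2_0(Y)$, restricted to $\Sigma$, is weakly contained in the regular representation of $\Sigma$. As $\Sigma$ is not amenable, it has no almost invariant vectors in that tensor power, hence none in $L^2_0(Y)$. Let $M$ be a basis of $\Sigma$.
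\end{proof}

\subsection*{Relative indices}

Let $G$ be a totally disconnected locally compact group and let $A,B<G$ be compact open subgroups. For an arbitrary subgroup $S<G$, not necessarily closed, set
$$i_S(A,B)=[S\cap A:S\cap A\cap B]\qquad\text{and}\qquad\beta_S(A,B)=\frac{i_S(A,B)}{i_S(B,A)}\in\QQ_{>0}.$$
The integer $i_S(A,B)$ counts the cosets in $A/(A\cap B)$ that meet $S$. It is therefore a non-decreasing function of $S$, bounded by $[A:A\cap B]$.

\begin{lem}\label{lem:index}
Let $A,B,C<G$ be compact open subgroups.
\begin{enumerate}[(i)]
\item $\beta_S(A,B)\,\beta_S(B,C)=\beta_S(A,C)$.
\item If $S$ is compact, then $\beta_S(A,B)=[S:S\cap B]/[S:S\cap A]$.
\item If $S$ is the union of an increasing sequence of subgroups $S_k$, or the intersection of a decreasing sequence of compact subgroups $S_k$, then $i_{S_k}(A,B)=i_S(A,B)$ for all large $k$.
\end{enumerate}
\end{lem}

\begin{proof}
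For every open subgroup $W$ of $A\cap B$ we have $\beta_S(A,B)=[S\cap A:S\cap W]/[S\cap B:S\cap W]$. This gives~(i) and~(ii). For~(iii), there are only finitely many cosets to consider. A coset meets a union if and only if it meets one of its terms. Being compact, it meets a decreasing intersection of compact sets if and only if it meets all of them.
\end{proof}

\subsection*{Uniformly commensurable families}

A non-empty family $\sF$ of compact open subgroups of $G$ is \textbf{uniformly commensurable} if the indices $[A:A\cap B]$ are bounded for $A,B\in\sF$. We need to know that the Schlichting--Bergman--Lenstra construction involves no choice.

\begin{lem}\label{lem:core}
To every uniformly commensurable family $\sF$ one can associate a compact open subgroup $N(\sF)$ in such a way that the following hold.
\begin{enumerate}[(i)]
\item $N(\alpha\sF)=\alpha N(\sF)$ for every topological automorphism $\alpha$ of $G$.
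\item Let $\mathscr C$ be a countable set of compact open subgroups. On the uniformly commensurable subsets of $\mathscr C$, viewed as points of $\{0,1\}^{\mathscr C}$, the map $N$ is Borel and takes countably many values.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu$ be a left Haar measure on $G$. If $I$ is a finite intersection of members of $\sF$, set $n(I)=\max_{A\in\sF}[I:I\cap A]$. Notice that $[I:I\cap A]$ is the number of cosets of $A$ in the set $IA$, so that $n(J)\leq n(I)$ when $J\se I$. Let $n_0$ be the least value of $n$ and let $\mathscr I$ be the set of those $I$ which achieve it. Then $\mathscr I$ is closed under finite intersections. For $I\in\mathscr I$, define
$$\sF_I=\{A\in\sF : [I:I\cap A]=n_0\},\qquad N_I=\{x\in G : xIA=IA\text{ for all }A\in\sF_I\}.$$
The subgroup $N_I$ contains $I$ and is contained in $IA$ for each $A\in\sF_I$. Hence it is compact and open, and $\mu(N_I)\leq n_0\,\mu(A)$ is bounded independently of $I$.

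Let $J\se I$ be elements of $\mathscr I$ and let $A\in\sF_J$. The set $JA$ consists of $n_0$ cosets of $A$, and it is contained in $IA$, which consists of at most $n_0$ cosets. Thus $JA=IA$ and $A\in\sF_I$. It follows that $N_I\se N_J$. The subgroups $N_I$ therefore form a directed family of bounded measure. As a proper inclusion at least doubles the measure, this family has a largest member, which we call $N(\sF)$.

Assertion~(i) is clear. For~(ii), observe that $N_I$ is a union of some of the finitely many cosets of $I$ in $IA$, which leaves countably many possibilities altogether. Each step of the definition quantifies over a countable set only, so the fibres of $N$ are Borel.
\end{proof}

\section{Vanishing of the drift}\label{sec:drift}

\subsection*{Displacement}

Let $\Gamma$ act by topological automorphisms on a totally disconnected locally compact group $G$. Fix a compact open subgroup $U<G$ and the left Haar measure $\mu$ with $\mu(U)=1$. By Theorem~\ref{thm:NST}, the action of $\Gamma$ preserves $\mu$. The function
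$$\ell(\gamma)=\log\,[U:U\cap\gamma U]=-\log\mu(U\cap\gamma U)$$
is therefore symmetric. It is also subadditive, and hence bounded by a multiple of the word length.

For $g\in H$ we set $U(g)=\gamma(g)U$, so that $U(\gamma g)=\gamma U(g)$ for all $\gamma\in\Gamma$. Define
$$L(h,y)=\log\,[U(g):U(g)\cap U(gh)]=\ell\big(\gamma(g)\inv\gamma(gh)\big),\qquad\delta(h)=\int_YL(h,y)\,dy .$$
By Lemma~\ref{lem:integrable}, each $L(h,\cdot)$ lies in $L^2(Y)$ and $\delta$ is bounded on compact sets. Moreover $\delta(hh')\leq\delta(h)+\delta(h')$. Thus a diagonal flow has a well-defined \textbf{drift}
$$\lambda=\lim_{n\to\infty}\frac{\delta(a_n)}{n}\geq0 .$$
The goal of this section is the following statement.

\begin{prop}\label{prop:drift}
Let $(a_t)$ be a diagonal flow as in Lemma~\ref{lem:commuting}. Then its drift is zero.
\end{prop}

We fix $(a_t)$ and $M$ as in that lemma and write $a=a_1$. Let $Z$ be the subgroup of $H$ generated by $M$ and by the elements $a_t$ with $t\in\QQ$. It is countable and centralises the flow.

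\subsection*{Integer-valued cocycles}

\begin{lem}\label{lem:integer}
Let $c\colon Z\times Y\to\ZZ$ be such that each $c(z,\cdot)$ belongs to $L^2(Y)$ and
$$c(zz',y)=c(z,y)+c(z',yz).$$
Then $\int_Yc(a,y)\,dy=0$.
\end{lem}

\begin{proof}
Write $c(z)$ for $c(z,\cdot)$, so that $c(zz')=c(z)+\kappa(z)c(z')$. The mean $\chi(t)=\int_Y c(a_t)$ defines a homomorphism $\chi\colon\QQ\to\RR$. Set $b(t)=c(a_t)-\chi(t)\in L^2_0(Y)$. For $m\in M$, the relation $ma_t=a_tm$ yields
$$\kappa(m)b(t)-b(t)=\kappa(a_t)c(m)-c(m).$$
The right hand side has norm at most $2\|c(m)\|$. By~\eqref{eq:gap}, the vectors $b(t)$ are bounded independently of $t\in\QQ$.

A bounded cocycle with values in a Hilbert space is a coboundary. Hence there is a real function $f\in L^2(Y)$ such that, for every $t\in\QQ$ and almost every $y$,
$$c(a_t,y)=\chi(t)+f(ya_t)-f(y).$$
Since the left hand side is an integer, $e^{2\pi if}$ is an eigenfunction of $a_t$ with eigenvalue $e^{-2\pi i\chi(t)}$. A mixing transformation has no eigenvalue other than $1$, so $\chi(t)\in\ZZ$ by Theorem~\ref{thm:spectral}(iii). The only homomorphism $\QQ\to\ZZ$ is zero.
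\end{proof}

\subsection*{A modular cocycle at infinity}

Choose finite sets $1\in F_1\se F_2\se\cdots$ with union $Z$. For $g\in H$ and $j\geq1$, define
$$V^j(g)=\bigcap_{z\in F_j}U(gz),\qquad N^j(g)=\bigcup_{k\geq0}\ \bigcap_{n\geq k}V^j(ga^n).$$
Thus $N^j(g)$ is the subgroup of those elements of $G$ which belong to $V^j(ga^n)$ for all large $n$. The sequence $N^j(g)$ decreases with $j$. Given compact open subgroups $A$ and $B$, the positive integers $i_{N^j(g)}(A,B)$ are consequently constant for large $j$, and we may define
$$\beta_g(A,B)=\lim_{j\to\infty}\beta_{N^j(g)}(A,B)\in\QQ_{>0}.$$
The purpose of the limit in $j$ is to gain invariance under $Z$.

\begin{lem}\label{lem:cocycle}
We have $\beta_{gz}=\beta_g$ for all $g\in H$ and $z\in Z$. The formula
$$\omega(z,\Gamma g)=\beta_g\big(U(gz),U(g)\big)$$
defines a measurable map $\omega\colon Z\times Y\to\QQ_{>0}$ satisfying $\omega(zz',y)=\omega(z,y)\,\omega(z',yz)$. Moreover, $\omega(z,y)$ is a quotient of two positive integers which are both at most $e^{L(z,y)}$.
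\end{lem}

\begin{proof}
Given $j$, choose $j'$ such that $F_{j'}$ contains $zF_j$ and $z\inv F_j$. Since $z$ commutes with $a$, we have
$$V^{j'}(ga^n)\se V^j(gza^n)\qquad\text{and}\qquad V^{j'}(gza^n)\se V^j(ga^n)$$
for all $n$. Hence $N^{j'}(g)\se N^j(gz)$ and $N^{j'}(gz)\se N^j(g)$. As $i_S(A,B)$ is monotone in $S$, the two sequences of subgroups lead to the same limit. Thus $\beta_{gz}=\beta_g$.

Replacing $g$ by $\gamma g$ amounts to applying the automorphism $\gamma$ to all the subgroups involved, so $\omega$ is well defined. By Lemma~\ref{lem:index}(iii), the function $\omega(z,\cdot)$ is an iterated pointwise limit of functions depending on finitely many of the elements $\gamma(gh)$, and so it is measurable. Lemma~\ref{lem:index}(i) gives
$$\omega(zz',y)=\beta_{gz}\big(U(gzz'),U(gz)\big)\,\beta_g\big(U(gz),U(g)\big)=\omega(z',yz)\,\omega(z,y).$$
The last assertion holds because $U(g)\cap U(gz)$ has index $e^{L(z,y)}$ in both $U(g)$ and $U(gz)$.
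\end{proof}

We have passed to infinite intersections, and it is not obvious that the groups $N^j(g)$ remember anything about the drift. The following estimate shows that they do.

\begin{lem}\label{lem:lower}
We have $\int_Y\log\omega(a,y)\,dy\geq\lambda$.
\end{lem}

\begin{proof}
Fix $j$. For $g\in H$, we abbreviate
$$U_n=U(ga^n),\qquad V_n=V^j(ga^n),\qquad V_{[k,m]}=\bigcap_{n=k}^mV_n,\qquad S_k=\bigcap_{n\geq k}V_n .$$
Thus $V_n\se U_n$, and $N^j(g)$ is the increasing union of the compact groups $S_k$. All the indices below are functions on $Y$, and we denote the integral over $Y$ by $\mathbf E$. Replacing $g$ by $ga$ increases all subscripts by one and does not change integrals. The number $C_j=\mathbf E\log[U_0:V_0]$ is finite, being at most $\sum_{z\in F_j}\delta(z)$.

\medskip\noindent
\emph{First step.} Set $\phi(k)=\mathbf E\log[S_k:S_k\cap U_0]$. Since $S_k\se U_k$, we have $\phi(k)\leq\delta(a^k)<\infty$. By Lemma~\ref{lem:index}(ii),
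$$\mathbf E\log\beta_{S_k}(U_1,U_0)=\mathbf E\log[S_k:S_k\cap U_0]-\mathbf E\log[S_k:S_k\cap U_1]=\phi(k)-\phi(k-1).$$
The integrand on the left is bounded in absolute value by $L(a,\cdot)$. By Lemma~\ref{lem:index}(iii), it converges pointwise to $\log\beta_{N^j(g)}(U_1,U_0)$. Dominated convergence and Ces\`aro averaging give
\begin{equation}\label{eq:phi}
\mathbf E\log\beta_{N^j(g)}(U_1,U_0)=\lim_{k\to\infty}\frac{\phi(k)}{k}.
\end{equation}

\medskip\noindent
\emph{Second step.} Set
$$\eta_m=\mathbf E\log[V_{[1,m]}:V_{[0,m]}]\qquad\text{and}\qquad\eta=\mathbf E\log[S_1:S_0].$$
These two indices are $i_{V_{[1,m]}}(V_1,V_0)$ and $i_{S_1}(V_1,V_0)$ respectively. Both are at most $[U_1:U_1\cap U_0]\,[U_0:V_0]$, whose logarithm is integrable. Hence $\eta_m\to\eta<\infty$, again by Lemma~\ref{lem:index}(iii) and dominated convergence. Telescoping along the chains $S_k\supseteq S_{k-1}\supseteq\cdots\supseteq S_0$ and $V_k\supseteq V_{[k-1,k]}\supseteq\cdots\supseteq V_{[0,k]}$, we find
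\begin{equation}\label{eq:entropy}
\mathbf E\log[S_k:S_0]=k\eta,\qquad\mathbf E\log[V_k:V_{[0,k]}]=\eta_1+\cdots+\eta_k=k\eta+o(k).
\end{equation}

\medskip\noindent
\emph{Third step.} The group $S_k\cap U_0$ is contained in $V_k\cap U_0$, and its intersection with $V_{[0,k]}$ is $S_0$. Therefore
$$\frac{[S_k:S_0]}{[S_k:S_k\cap U_0]}=[S_k\cap U_0:S_0]\leq[V_k\cap U_0:V_{[0,k]}]=\frac{[V_k:V_{[0,k]}]}{[V_k:V_k\cap U_0]}.$$
In addition, $[U_k:U_k\cap U_0]\leq[U_k:V_k]\,[V_k:V_k\cap U_0]$. Taking logarithms, integrating and using~\eqref{eq:entropy}, we obtain
$$\phi(k)\ \geq\ \mathbf E\log[V_k:V_k\cap U_0]-o(k)\ \geq\ \delta(a^k)-C_j-o(k).$$
In view of~\eqref{eq:phi}, this shows that $\mathbf E\log\beta_{N^j(g)}(U_1,U_0)\geq\lambda$ for every $j$. The integrand is dominated by $L(a,\cdot)$ and converges to $\log\omega(a,\cdot)$ as $j\to\infty$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:drift}]
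For each prime $p$, let $c_p(z,y)\in\ZZ$ be the $p$-adic valuation of $\omega(z,y)$. By Lemma~\ref{lem:cocycle}, each $c_p$ satisfies the cocycle identity of Lemma~\ref{lem:integer}, and
$$\sum_p|c_p(z,y)|\log p\ \leq\ 2L(z,y).$$
In particular $c_p(z,\cdot)\in L^2(Y)$, so that $c_p(a,\cdot)$ has mean zero by Lemma~\ref{lem:integer}. The same bound allows us to integrate the identity $\log\omega=\sum_pc_p\log p$ term by term. Thus $\log\omega(a,\cdot)$ has mean zero, and Lemma~\ref{lem:lower} gives $\lambda=0$.
\end{proof}

\section{Invariant compact open subgroups}\label{sec:invariant}

We keep the notation of Section~\ref{sec:drift} and assume now that the simple factor $H_1$ has property~(T). Set $H'=H/H_1$. This is a connected Lie group, trivial if $H$ is simple, and $\Gamma$ acts on it by left translations through a dense subgroup. As $\Gamma$ preserves $\mu$, it also acts unitarily on $L^2(G)$.

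\subsection*{Invariant vectors}

\begin{prop}\label{prop:vector}
There is a continuous $\Gamma$-equivariant map $\Phi\colon H'\to L^2(G)$ such that $\|\Phi(h)\|=1$ for all $h \in H'$.
\end{prop}

\begin{proof}
Let $E\se L^2(G)$ be the closed span of the indicator functions of the subgroups $\gamma U$; it is separable and $\Gamma$-invariant. Let $(\pi,\sH)$ be the representation of $H$ induced from $E$. Thus $\sH$ consists of the measurable $\Gamma$-equivariant maps $H\to E$ whose norm is square-integrable on $Y$, and $H$ acts by right translations.

Consider the unit vector $v\in\sH$ given by $v(g)=\mathbf 1_{U(g)}$. By Jensen's inequality,
$$\la\pi(h)v,v\ra=\int_Y\mu\big(U(g)\cap U(gh)\big)\,dy=\int_Ye^{-L(h,y)}\,dy\ \geq\ e^{-\delta(h)}.$$
Let $K_1<H_1$ be a maximal compact subgroup, let $\bar v=\int_{K_1}\pi(k)v\,dk$, and let $C'$ be a bound for $\delta$ on $K_1$. Choose a diagonal flow $(a_t)$ in $H_1$ as in Lemma~\ref{lem:commuting}. Since $\delta$ is subadditive,
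$$\la\pi(a_n)\bar v,\bar v\ra=\iint\la\pi(k'a_nk)v,v\ra\,dk\,dk'\ \geq\ e^{-\delta(a_n)-2C'}.$$
By Proposition~\ref{prop:drift}, the right hand side does not decay exponentially. Theorem~\ref{thm:spectral}(i) shows that $H_1$ has almost invariant vectors in $\sH$. By property~(T), it has a non-zero invariant vector.

The space of $H_1$-invariant vectors is preserved by $H$, since $H_1$ is normal. Convolving with a suitable compactly supported continuous function on $H$, we obtain a non-zero $H_1$-invariant vector which is a continuous map $H\to E$. It descends to a continuous equivariant map $\Phi\colon H'\to E$. The function $\|\Phi\|$ is constant because $\Gamma$ has dense image in $H'$, and we can normalise it to be~$1$.
\end{proof}

\subsection*{From vectors to subgroups}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $\Phi$ be as in Proposition~\ref{prop:vector} and let $\rho$ be the left regular representation of $G$. For $h\in H'$ and $x\in G$, set
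$$\psi_h(x)=\la\rho(x)\Phi(h),\Phi(h)\ra .$$
The function $\psi_h$ is continuous, vanishes at infinity and takes the value $1$ at the identity. It depends continuously on $h$ for the uniform norm, and $\psi_{\gamma h}(\gamma x)=\psi_h(x)$ for all $\gamma\in\Gamma$. By van Dantzig's theorem, we can choose a compact open subgroup $W<G$ and an open identity neighbourhood $O\se H'$ such that $|\psi_h|>1/2$ on $W$ for all $h\in O$. Define
$$\sF(h)=\{\gamma\inv W : \gamma\in\Gamma,\ \gamma h\in O\}\qquad(h\in H').$$
This family is non-empty by density, and $\sF(\gamma h)=\gamma\sF(h)$.

We claim that $\sF(h)$ is uniformly commensurable. Indeed, all its members lie in the relatively compact set $\{|\psi_h|>1/2\}$. Fix $A_0\in\sF(h)$ and cover that set by finitely many, say $r$, left cosets of $A_0$. Then $[A:A\cap A_0]\leq r$ for all $A\in\sF(h)$. Since $\mu(A)=\mu(A_0)$, we also have $[A_0:A\cap A_0]\leq r$. Hence $[A:A\cap B]\leq r^2$ for all $A,B\in\sF(h)$, as claimed.

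For each subgroup $A$, the set of those $h$ with $A\in\sF(h)$ is open. By Lemma~\ref{lem:core}, the map $h\mapsto N(\sF(h))$ is therefore a $\Gamma$-equivariant Borel map from $H'$ to a countable set of compact open subgroups. Let $W_0$ be a value whose fibre $X\se H'$ has positive Haar measure. By Steinhaus' theorem, $XX\inv$ contains an open identity neighbourhood $O'$. If the image of $\gamma\in\Gamma$ lies in $O'$, then $\gamma X$ meets $X$, and hence $\gamma W_0=W_0$.

Let $\Gamma_0$ be the stabiliser of $W_0$ in $\Gamma$. We have just seen that it contains the pre-image of $O'$. The closure of its image in $H'$ is thus an open subgroup, and equals $H'$ by connectedness. Given any $\gamma\in\Gamma$, there is consequently $\gamma_0\in\Gamma_0$ such that $\gamma_0\inv\gamma$ maps into $O'$. This shows that $\Gamma_0=\Gamma$, so that $W_0$ is $\Gamma$-invariant.
\end{proof}

\section{On commensurated subgroups}

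\subsection*{Completions}

\begin{proof}[Proof of Corollary~\ref{cor:outer}]
We may assume that $\Delta$ is generated by $\varphi(\Gamma)$ and $\Lambda$, so that $\Lambda$ is commensurated in $\Delta$. Let $G$ be the closure of the image of $\Delta$ in $\Sym(\Delta/\Lambda)$ for the topology of pointwise convergence. The stabiliser $U<G$ of the trivial coset is open and its pre-image in $\Delta$ is $\Lambda$. It is the closure of the image of $\Lambda$, and it is compact since the orbits of $\Lambda$ in $\Delta/\Lambda$ are finite. Thus $G$ is a totally disconnected locally compact group, on which $\Gamma$ acts by conjugation.

Theorem~\ref{thm:fixed} provides a compact open subgroup $W_0<G$ normalised by the image of $\Gamma$. As $W_0$ is commensurable with $U$, its pre-image in $\Delta$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MZ}]
By Corollary~\ref{cor:outer} applied to the identity map of $\Gamma$, a commensurated subgroup is commensurable with a normal one. We conclude by Theorem~\ref{thm:NST}.
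\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:targets}]
In~(i), the pre-image of a compact open subgroup is commensurated in $\Gamma$. If it is finite, the kernel is finite and the image is discrete. If it has finite index, the image is relatively compact. It follows that a totally disconnected locally compact group containing a dense image of $\Gamma$ is discrete or profinite. A topologically simple profinite group is finite, whence~(ii). For~(iii), the vertex stabilisers of a connected locally finite graph are pairwise commensurable, hence commensurated, and Theorem~\ref{thm:MZ} applies.
\end{proof}

\subsection*{Normalisers}

The reduction of the $S$-arithmetic statement to Corollary~\ref{cor:outer} follows the strategy of~\cite{SW}.

\begin{proof}[Proof of Corollary~\ref{cor:Sarith}]
The group $\Gamma=\GG(\sO_{S_\infty})$ embeds as an irreducible lattice in the product of the non-compact groups $\GG(k_v)$ with $v\in S_\infty$. This product is connected because $\GG$ is simply connected, and so it satisfies the hypotheses of Theorem~\ref{thm:MZ}. Let $\Lambda<\GG(\sO_S)$ be infinite and commensurated. By Corollary~\ref{cor:outer}, we may assume that the normaliser $\Delta$ of $\Lambda$ in $\GG(\sO_S)$ contains $\Gamma$. It suffices to prove that $\Delta$ is commensurable with some $\GG(\sO_T)$. Indeed, the normal subgroup theorem for $S$-arithmetic groups~\cite[Chapter~VIII]{Mar} then shows that $\Lambda$ has finite index in $\Delta$.

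Let $\overline\Delta$ and $\overline\Gamma$ denote the closures of $\Delta$ and $\Gamma$ in $\prod_{v\in S\setminus S_\infty}\GG(k_v)$. By strong approximation~\cite[Theorem~7.12]{PR}, the compact group $\overline\Gamma$ is open. Hence $\overline\Delta=\Delta\overline\Gamma$ is open. Since $\GG(\sO_S)\cap\overline\Gamma=\Gamma$, we deduce that $\Delta=\GG(\sO_S)\cap\overline\Delta$.

Let $T$ consist of $S_\infty$ together with the places $v$ at which $\overline\Delta$ has non-compact projection. By a theorem of Tits (see~\cite{Pra}), every proper open subgroup of $\GG(k_v)$ is compact when $v$ is finite. For $v\in T\setminus S_\infty$, the projection of $\overline\Delta$ is therefore all of $\GG(k_v)$. Then $\overline\Delta\cap\GG(k_v)$ is an open normal subgroup of $\GG(k_v)$, hence is the whole group, because $\GG(k_v)$ is simple modulo its finite centre. Thus $\overline\Delta$ is the product of $\prod_{v\in T\setminus S_\infty}\GG(k_v)$ with a compact open subgroup of the remaining factors. It follows that $\Delta$ is commensurable with $\GG(\sO_T)$.
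\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:GS}]
By Corollary~\ref{cor:outer}, we may assume that the normaliser $\Delta$ of $\Lambda$ in $H$ contains $\Gamma$. The group $\Delta$ is closed, and its Lie algebra is an ideal by the Borel density theorem. If $\Delta=H$, then the discrete group $\Lambda$ is central, hence finite, which is excluded. Therefore $\Delta$ is discrete, and so it is a lattice containing $\Gamma$ with finite index. By Theorem~\ref{thm:NST}, its infinite normal subgroup $\Lambda$ has finite index as well.
\end{proof}

\subsection*{Open problems}

Proposition~\ref{prop:drift} holds for all irreducible lattices of higher rank. Property~(T) enters only in Proposition~\ref{prop:vector}, to exclude a displacement which is sublinear but unbounded. Our argument does not exclude it in the remaining case.

\begin{question}
Do Theorems~\ref{thm:MZ} and~\ref{thm:fixed} hold for uniform irreducible lattices in $\SL_2(\RR)\times\SL_2(\RR)$?
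\end{question}

The divisibility of the flow is essential in Lemma~\ref{lem:integer}, and Theorem~\ref{thm:fixed} is false for a lattice in $\SL_3(\QQ_p)$, as its action on $\QQ_p^3$ shows. The following case of the conjecture thus requires another idea.

\begin{question}
Is every commensurated subgroup of a lattice in $\SL_3(\QQ_p)$ finite or of finite index?
\end{question}

\end{document}
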